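\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Haus}[1]{{\mathscr H}^{#1}}
\newcommand{\Leb}[1]{{\mathscr L}^{#1}}
\newcommand{\uno}{{\bf 1}}
\newcommand{\bb}{{\bf b}}
\newcommand{\BB}{{\bf B}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}

\begin{document}

\title[Expansive shocks and well posedness]{Expansive shocks are the only obstruction to uniqueness\\ for the continuity equation\\ with vector fields of bounded deformation}
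\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the bounded vector fields in $L^1_tBD_x$ for which bounded solutions of the continuity equation, of arbitrary sign, are unique. Nothing is assumed about the divergence or about regularity in time. Uniqueness holds if and only if the field has no expansive shock, that is, no piece of a space-time Lipschitz hypersurface from which it points away on both sides (Theorem~\ref{thm:uniq}). This is new also for $BV$ fields. For unbounded fields, uniqueness holds whenever the divergence has no positive jump part; in particular, a Cantor part is harmless. We also obtain a pointwise chain rule for the divergence which includes the Cantor part. These results come from a Lagrangian theorem: characteristics with bounded densities can merge only on a rectifiable set.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

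We fix $d\ge2$, $T\in(0,\infty)$ and a Borel vector field $\bb:(0,T)\times\R^d\to\R^d$ with
\begin{equation}\label{eq:BD}
\bb\in L^1\bigl((0,T);BD(B_R)\bigr)\qquad\text{for all $R>0$.}
\end{equation}
We set $\bb_t=0$ for $t\notin(0,T)$ and $\BB=(1,\bb)$. Our subject is the continuity equation
\begin{equation}\label{eq:CE}
D\cdot(\rho\BB)=\partial_t\rho+{\rm div}(\bb\rho)=0 .
\end{equation}
For the initial value problem we work in the class $\cR$ of weakly continuous solutions in $L^\infty_t(L^1\cap L^\infty)_x$, under the usual growth condition
\begin{equation}\label{eq:growth}
\frac{|\bb|}{1+|x|}\in L^1\bigl((0,T);L^\infty(\R^d)\bigr)+L^1\bigl((0,T);L^1(\R^d)\bigr).
\end{equation}

The uniqueness theorems of DiPerna and Lions \cite{DL} for Sobolev fields, of Ambrosio \cite{A} for $BV$ fields, and of Ambrosio, Crippa and Maniglia \cite{ACM} for $SBD$ fields all require ${\rm div}\,\bb_t\ll\Leb d$. Some condition on the divergence is needed, as the following well-known example shows (see \cite[Example~1.1]{ABRV}).

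\begin{example}\label{ex}
If $\bb(x)={\rm sign}(x_d)e_d$ and $g\in C_c(\R^{d-1})$, then $\rho_t(x)=g(x')\,{\rm sign}(x_d)\uno_{\{|x_d|<t\}}$ solves \eqref{eq:CE} with $\rho_0=0$.
\end{example}

For this reason the theory with singular divergence has dealt with restricted classes of solutions. Bianchini and Bonicatto \cite{BB} proved uniqueness for nearly incompressible $BV$ fields, where every bounded solution is dominated by a nonnegative one. Ambrosio, Bianchini, Renzi and Vitillaro \cite{ABRV} proved uniqueness of nonnegative solutions for $BV$ fields, and for bounded $SBD$ fields with divergence bounded below and $\partial_t\bb$ a measure. They ask whether the last assumption can be dropped, and they point out that the $BD$ case is open even for divergence-free fields. For one-sided Lipschitz fields in the expansive regime, Lions and Seeger \cite{LS} showed that $\rho$ is the reversible solution of \cite{BJM} exactly when $|\rho|$ is also a solution. These results leave open which fields have unique signed solutions, and whether a Cantor part of the divergence can create mass of both signs as the jump in Example~\ref{ex} does.

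\medskip

We show that Example~\ref{ex} displays the only mechanism of nonuniqueness. A locally bounded field satisfying \eqref{eq:BD} has two countably $\Haus d$-rectifiable sets $\Sigma_e$ and $\Sigma_c$, its expansive and compressive shocks. We prove that every bounded solution satisfies
$$
D\cdot(|\rho|\BB)=2|\Tr(\rho\BB)|\bigl(\Haus d\res\Sigma_e-\Haus d\res\Sigma_c\bigr),
$$
and that uniqueness in $\cR$ on all intervals $(0,T')$ is \emph{equivalent} to $\Haus d(\Sigma_e)=0$. In one space dimension, the absence of such ``rarefaction shocks'' is the basis of the $L^1$ estimates in \cite{GL}. In several dimensions, a necessary and sufficient condition of a different nature is known for planar, autonomous, divergence-free fields \cite{ABC}.

For unbounded fields we prove a sufficient condition: solutions are unique if the divergence has no positive jump part. This covers all $BD$ fields that are continuous in space, and all divergence-free ones. For locally bounded fields, nonnegative solutions are always unique. Thus both problems from \cite{ABRV} mentioned above are solved along the way.

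The same analysis applies to the chain rule problem of Ambrosio, De Lellis and Mal\'y \cite{ADM}: to compute $D\cdot(h(w)\BB)$ from $D\cdot\BB$ and $D\cdot(w\BB)$. Their formula for the Cantor part contains an undetermined error term. Bianchini and Gusev \cite{BG} showed that this term can be nonzero and computed it for steady nearly incompressible planar fields. For $BV$ fields, \cite{BB} gives a formula as an integral over characteristics. In Theorem~\ref{thm:chain} we obtain a pointwise formula, involving at most two values of $w$, for bounded $BD$ fields in every dimension.

\medskip

The proofs are Lagrangian. Where $|\rho|$ loses mass, a characteristic of $\rho^+$ and one of $\rho^-$ end at the same point. The untanglement property of \cite{BB,ABRV} forbids crossings but allows common endpoints. Theorem~\ref{thm:merge} shows that such endpoints lie on a rectifiable set.

A blow-up argument alone cannot give this, since a measure can look flat at most scales without being rectifiable. Our main tool, Proposition~\ref{prop:order}, turns information at \emph{one} scale into information at all smaller scales. If $\bb$ is close to a one-dimensional compression, two families of characteristics that start on opposite sides of a hyperplane remain exactly separated by a Lipschitz graph, after a small mass is discarded. The graph is chosen at each time by minimization, and its optimality is used through Kantorovich duality. (Duality is used in a different way in \cite{BB,ABRV}.) In Sections~\ref{sec:blow} and~\ref{sec:merge} we find one scale at which this proposition applies. Since $BV$ is not dense in $BD$ \cite{LN}, we work directly with the symmetric gradient. We use neither the untanglement theorem of \cite{BB} nor a rank-one theorem.

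\section{Preliminary definitions and results}

{\bf Main notation.} Given a unit vector $n$, we write $x'=x-(x\cdot n)n$, and $a\odot n=\frac12(a\otimes n+n\otimes a)$. For a kernel $K$ on $\R^d$ we set $K_r=r^{-d}K(\cdot/r)$. Convolutions act in space only, $\varphi$ is the standard Gaussian, and $P_rv=v*\varphi_r$. The total mass of a nonnegative measure $\Pi$ is $|\Pi|$.

We write $E\bb=\Leb1\otimes E\bb_t$ for the symmetric gradient; its trace is $D\cdot\BB$. The jump part of the divergence is $D^j\cdot\BB=\Leb1\otimes({\rm div}\,\bb_t\res J_{\bb_t})$. By \cite{ACD}, the restriction of $E\bb_t$ to a countably $\Haus{d-1}$-rectifiable set is concentrated on the jump set $J_{\bb_t}$. A \emph{characteristic} is an absolutely continuous solution of $\dot\gamma=\bb_t(\gamma)$ on a nondegenerate compact interval.

\subsection{Commutators and Lagrangian representations}

The first lemma is the commutator estimate of \cite{ACM}; see also \cite[Section~2.3]{ABRV}. Here and below $\Omega\subseteq\R^{1+d}$ is open.

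\begin{lemma}\label{lem:comm}
Let $w\in L^\infty(\Omega;\R^N)$ be such that all $D\cdot(w_i\BB)$ are Radon measures, and let $h$ be Lipschitz on a ball containing the range of $w$. Then $D\cdot(h(w)\BB)$ is a Radon measure and
$$
|D\cdot(h(w)\BB)|\le C(d,N,\|w\|_\infty)\,\|h\|_{W^{1,\infty}}\Bigl(|E\bb|+\sum_i|D\cdot(w_i\BB)|\Bigr).
$$
\end{lemma}

\begin{proof}
For a radial mollifier $\eta$,
$$
(\partial_t+\bb\cdot\nabla)(w*\eta_\eps)=(D\cdot(w\BB))*\eta_\eps+\int w(y)(\bb(x)-\bb(y))\cdot\nabla\eta_\eps(x-y)\,dy .
$$
As $\nabla\eta_\eps(x-y)$ is parallel to $x-y$, the integral is bounded by $\|w\|_\infty K_\eps*|E\bb|$ for a compactly supported $K\in L^1$. For $h\in C^1$, apply the chain rule (after an auxiliary mollification in time) and let $\eps\to0$. Lipschitz $h$ are reached by approximation.
\end{proof}

We use the following form of Smirnov's theorem \cite{S}; see \cite[Definition~6.1 and Proposition~6.3]{ABRV}.

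\begin{theorem}\label{thm:rep}
Let $w\ge0$ be bounded with compact support in $\R^{1+d}$, and let $\sigma=D\cdot(w\BB)$ be a finite measure. Then there is a finite measure $\eta$ on characteristics $\gamma:[t^-,t^+]\to\R^d$ such that
$$
\iint_{t^-}^{t^+}\phi(t,\gamma(t))\,dt\,d\eta=\int\phi\, w\,d\Leb{1+d}\qquad\text{for all Borel $\phi\ge0$,}
$$
and the points $(t^-,\gamma(t^-))$ and $(t^+,\gamma(t^+))$ have laws $\sigma^+$ and $\sigma^-$ respectively.
\end{theorem}

\subsection{Traces}

In this subsection $\bb\in L^\infty_{\rm loc}(\R^{1+d})$. A \emph{front} is a set $\Gamma=\{(t,x):x\cdot n=f(t,x')\}$ with $|n|=1$ and $f$ Lipschitz. A locally bounded field ${\bf C}$ whose divergence is a measure has inner normal traces $\Tr^\pm{\bf C}$ from the two sides $U^\pm=\{\pm(x\cdot n-f)>0\}$. These traces are local, and
\begin{equation}\label{eq:jump}
D\cdot(\uno_{U^\pm}{\bf C})=\uno_{U^\pm}D\cdot{\bf C}+\Tr^\pm{\bf C}\,\Haus d\res\Gamma ;
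\end{equation}
see \cite{ACM}. In particular $(D\cdot{\bf C})\res\Gamma=(\Tr^+{\bf C}+\Tr^-{\bf C})\Haus d\res\Gamma$. We set $\theta^\pm=\Tr^\pm\BB$.

The next lemma is \cite[Theorem~4.2]{ACM} when $\BB$ is $BD$ in space-time. We check that the extension argument used there needs no regularity in time.

\begin{lemma}\label{lem:trace}
For $w$ as in Lemma~\ref{lem:comm} there are functions $w^\pm$ on $\Gamma\cap\Omega$, with values in the closed convex hull of the range of $w$, such that $\Tr^\pm(h(w)\BB)=h(w^\pm)\theta^\pm$ for all Lipschitz $h$.
\end{lemma}

\begin{proof}
We argue locally, on the upper side. For a.e.\ $t$ the field $\bb_t$ has a strong trace $\bb^+$ on the time slice of $\Gamma$. By dominated convergence, the averages of $|\bb-\bb^+|$ across the strips $\{0<x\cdot n-f<\delta\}$ tend to $0$ in $L^1(\Gamma)$. Normal traces are weak limits of such averages. Hence $\theta^+=(1,\bb^+)\cdot\nu_\Gamma$ and $\Tr^+(w\BB)=w^+\theta^+$, where $w^+$ is a weak$^*$ limit point of the averages of $w$.

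By Gagliardo's theorem we can redefine $\bb$ and $w$ in $U^-$ as bounded space-time $W^{1,1}$ functions with traces $\bb^+$ and $w^+$. The new field satisfies \eqref{eq:BD}, and neither $E\bb$ nor $D\cdot(w\BB)$ charges $\Gamma$. By Lemma~\ref{lem:comm}, neither does $D\cdot(h(w)\BB)$. So the upper trace of $h(w)\BB$ is the opposite of the new lower one, which is $-h(w^+)\theta^+$.
\end{proof}

\section{Shocks, merging characteristics and well posedness}

\begin{definition}[Shocks]
Let $\bb\in L^\infty_{\rm loc}(\R^{1+d})$. The set $\Sigma_e$ of \emph{expansive shocks} is the $\Haus d$-essential union, over all fronts, of the sets $\{\theta^+>0,\ \theta^->0\}$. The set $\Sigma_c$ of \emph{compressive shocks} is defined in the same way from $\{\theta^+<0,\ \theta^-<0\}$.
\end{definition}

The Radon measure $D\cdot\BB$ has nonzero density $\theta^++\theta^-$ on these sets, so countably many fronts suffice. If a front has spatial normal $\nu$ and normal speed $s$, it is expansive where $\bb^-\cdot\nu<s<\bb^+\cdot\nu$. The two traces of $\rho\BB$ are opposite when $\rho$ solves \eqref{eq:CE}, and we write $|\Tr(\rho\BB)|$ for their absolute value.

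\begin{theorem}[The defect of $|\rho|$]\label{thm:defect}
Let $\rho\in L^\infty_{\rm loc}(\Omega)$ solve \eqref{eq:CE} in $\Omega$, and let $\sigma=D\cdot(|\rho|\BB)$.
\begin{itemize}
\item[(a)] $\sigma^+\ll(D^j\cdot\BB)^+$ and $\sigma^-\ll(D^j\cdot\BB)^-$.
\item[(b)] If $\bb\in L^\infty_{\rm loc}(\R^{1+d})$, then $\sigma=2|\Tr(\rho\BB)|\bigl(\Haus d\res\Sigma_e-\Haus d\res\Sigma_c\bigr)$.
\end{itemize}
\end{theorem}

\begin{theorem}[Uniqueness]\label{thm:uniq}
Assume \eqref{eq:BD} and \eqref{eq:growth}.
\begin{itemize}
\item[(a)] If $D^j\cdot\BB\le0$, every solution $\rho\in\cR$ satisfies $\|\rho_t\|_1\le\|\rho_0\|_1$. In particular, solutions in $\cR$ are unique.
\item[(b)] If $\bb\in L^\infty_{\rm loc}(\R^{1+d})$, the following are equivalent:
\begin{itemize}
\item[(i)] $\Haus d(\Sigma_e)=0$;
\item[(ii)] for every $T'\le T$, solutions of class $\cR$ on $(0,T')$ are determined by their initial datum.
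\end{itemize}
If also ${\rm div}\,\bb_t\ge-\zeta(t)\Leb d$ with $\zeta\in L^1(0,T)$, they are equivalent to existence and uniqueness in $\cR$ on $(0,T)$ for all data in $L^1\cap L^\infty$.
\item[(c)] If $\bb\in L^\infty_{\rm loc}(\R^{1+d})$, a solution $\rho\in\cR$ is determined by $\rho_0$ and the traces of $\rho\BB$ on $\Sigma_e$. These traces vanish if $\rho\ge0$, so nonnegative solutions are unique.
\end{itemize}
\end{theorem}

Under the lower bound on the divergence, (a) or (c) and the results of \cite[Sections~3 and~4]{ABRV} give a unique and forward nonbranching regular Lagrangian flow.

\begin{theorem}[Chain rule]\label{thm:chain}
Let $\bb\in L^\infty_{\rm loc}(\R^{1+d})$, let $w$ be as in Lemma~\ref{lem:comm}, and set $m=|D\cdot\BB|+\sum_i|D\cdot(w_i\BB)|$. There are linear functionals $L_z$, $z\in\Omega$, such that
$$
D\cdot(h(w)\BB)=L_z(h)\,m\qquad\text{for all $h\in C^1(\R^N)$,}
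$$
and each $L_z$ has one of the two forms
$$
L_z(h)=c\,h(\tilde w)+v\cdot\nabla h(\tilde w),\qquad L_z(h)=c_1h(\tilde w_1)+c_2h(\tilde w_2).
$$
In the second form, $c_1c_2\le0$ for $m$-a.e.\ $z\notin\Sigma_e\cup\Sigma_c$.
\end{theorem}

The coefficients are found by taking $h$ affine. For scalar $w$ one obtains
$$
D\cdot(h(w)\BB)=\frac{\tilde w_1h(\tilde w_2)-\tilde w_2h(\tilde w_1)}{\tilde w_1-\tilde w_2}\,D\cdot\BB+\frac{h(\tilde w_1)-h(\tilde w_2)}{\tilde w_1-\tilde w_2}\,D\cdot(w\BB),
$$
with the quotients replaced by their limits where $\tilde w_1=\tilde w_2$. This is the formula of \cite{BG}. The steady problem of \cite{ADM} is the case where $\bb$ and $w$ do not depend on $t$.

We now state the Lagrangian result behind these theorems.

\begin{definition}[Merging families]\label{def:merge}
A \emph{pair} consists of two characteristics $\gamma_1,\gamma_2$ defined on the same interval $[\iota,\tau]$. A finite measure $\Pi$ on pairs is \emph{regular} if, for $i=1,2$ and every $t$, the law of $\gamma_i(t)$ under $\Pi\res\{\iota\le t<\tau\}$ is at most $\Leb d$. It is \emph{merging} if, $\Pi$-a.e., $\gamma_1(\tau)=\gamma_2(\tau)$ and the two curves coincide on no interval $[t,\tau]$ with $t<\tau$.
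\end{definition}

By Fatou's lemma it is enough to check regularity for a.e.\ $t$.

\begin{theorem}[Characteristics merge only at jumps]\label{thm:merge}
Let $\Pi$ be regular and merging, and let $\lambda$ be the law of $(\tau,\gamma_1(\tau))$. Then $\lambda\ll(D^j\cdot\BB)^-$. If $\bb\in L^\infty_{\rm loc}(\R^{1+d})$, then $\lambda$ is concentrated on countably many fronts.
\end{theorem}

\section{Preservation of order}\label{sec:order}

In this section we fix $a,n\in\R^d$ with $|n|=1$ and $a\cdot n<0$; constants may depend on them. We use coordinates $z=(x',y)$ with $n=e_d$. For $U=B(x,20dL)$ and $v\in BD(U)$, the size of $v$ and its distance from a one-dimensional compression are measured by
\begin{align*}
\cA(v;x,L)&=|Ev|(U)+L^{-1}\inf_{c\in\R^d}\|v-c\|_{L^1(U)},\\
\cD(v;x,L)&=\bigl|Ev-(a\odot n)|Ev|\bigr|(U)+L^{-1}\inf_{c,\phi}\|v-c-a\phi(y)\|_{L^1(U)},
\end{align*}
where $\phi$ ranges over scalar functions of one variable.

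We call a set of pairs $(\gamma^+,\gamma^-)$, defined on intervals $[t_0,\tau]$, \emph{ordered} if any two of its elements satisfy
\begin{equation}\label{eq:ordered}
\bigl(\tilde\gamma^-(t)-\gamma^+(t)\bigr)\cdot n\le\bigl|(\tilde\gamma^-(t)-\gamma^+(t))'\bigr|\qquad\text{for $t_0\le t\le\tau\wedge\tilde\tau$.}
\end{equation}
Curves are extended as constants after $\tau$. A sequence of pairs converges if the curves converge uniformly and the final times converge.

\begin{proposition}\label{prop:order}
For every $\vartheta>0$ there is $C_\vartheta$ with the following property. Let $\Pi$ be a regular measure on pairs $(\gamma^+,\gamma^-)$ defined on $[t_0,\tau]$, with $t_0<\tau\le t_1$. Assume that for some $y_0\in\R$, $L>0$ and some continuous curve $\xi$ one has, $\Pi$-a.e.,
$$
\gamma^+(t_0)\cdot n>y_0>\gamma^-(t_0)\cdot n,\qquad|\gamma^\pm-\xi|<L\quad\text{on $[t_0,\tau]$.}
$$
Then there is an ordered Borel set of $\Pi$-measure at least
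$$
|\Pi|-\int_{t_0}^{t_1}\bigl(\vartheta\cA+C_\vartheta\cD\bigr)(\bb_t;\xi(t),L)\,dt .
$$
\end{proposition}

Let $\cL_\kappa$ be the set of $\kappa$-Lipschitz functions on $\R^{d-1}$, let $Q=(-10,10)^d$, and write $\int_fH=\int H(x',f(x'))\,dx'$. For smooth $v$ and $f\in\cL_{1/2}$,
\begin{equation}\label{eq:traceineq}
\int_f\uno_{B_1}|v|\le C\bigl(\|v\|_{L^1(Q)}+\|Ev\|_{L^1(Q)}\bigr).
\end{equation}
To see this, integrate $\partial_m(v\cdot m)=Ev\,m\cdot m$ along lines with directions $m=e_d$ and $m=e_d+e_i$, $i<d$. The projection along each of these directions is bi-Lipschitz on the graph.

We first show that the normal component of an approximate compression is almost decreasing along a wide cone, with an error that is small on \emph{every} graph.

\begin{lemma}\label{lem:cone}
There is $\kappa_0\in(0,\frac12]$ such that for all $\kappa\in(0,\kappa_0]$ and $\vartheta>0$ the following holds with a constant $C_{\kappa,\vartheta}$. Let $v$ be smooth on $\overline Q$, let $Ev=(a\odot n)\mu+R$ with $\mu\ge0$, and, for some $c$ and $\phi$, set
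$$
A=\|v\|_{L^1(Q)}+\|Ev\|_{L^1(Q)},\qquad D=\|R\|_{L^1(Q)}+\|v-c-a\phi(y)\|_{L^1(Q)} .
$$
Then there is a Borel function $H\ge0$, vanishing outside $B_1$, such that $\int_fH\le\vartheta A+C_{\kappa,\vartheta}D$ for all $f\in\cL_\kappa$, and $u=v\cdot n$ satisfies
\begin{equation}\label{eq:cone}
u(z)-u(\tilde z)\le H(z)+H(\tilde z)\qquad\text{if $z,\tilde z\in B_1$ and $y-\tilde y\ge\kappa|x'-\tilde x'|$.}
\end{equation}
\end{lemma}

\begin{proof}
By homogeneity let $A=1$. If $D$ exceeds a threshold depending on $\kappa$ and $\vartheta$, then $H=\uno_{B_1}|u|$ works by \eqref{eq:traceineq}. So it suffices to obtain $\int_fH\le C\vartheta$ for $D$ small. Normalizing $\phi$ to have zero mean, we have $|c|+\|\phi\|_1\le C$, and we may subtract $c$ from $v$.

Let $g=(|R|+|v-a\phi|)\uno_Q$ and $\bar g(x')=\int g(x',y)\,dy$. Since $a_d<0$, we have $\partial_yu\le|R|$. Comparison with the averages of $u$ over $-2<y<-1$ and $1<y<2$ gives
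\begin{equation}\label{eq:crude}
|u(x',y)|\le C+2\bar g(x')\qquad\text{for $(x',y)\in Q$, $|y|\le1$.}
\end{equation}
Take $z\ne\tilde z$ as in \eqref{eq:cone} and put $\ell=y-\tilde y$. Let $\chi$ be a smooth probability density supported in $(\tilde y,y)$ with $|\chi'|\le C\ell^{-2}$, and set $\bar u=\int u(\cdot,t)\chi(t)\,dt$. Then
\begin{equation}\label{eq:vertical}
u(z)-u(\tilde z)\le\bar u(x')-\bar u(\tilde x')+\bar g(x')+\bar g(\tilde x').
\end{equation}

We estimate $\partial_i\bar u$ at a point $p\in(-3,3)^{d-1}$, for $i<d$. Let $m_i=a_de_i-a_ie_d$ and $w_i=v\cdot m_i$. Since $m_i\perp a$,
$$
|w_i|\le Cg,\qquad|\partial_{m_i}w_i|\le C|R|,\qquad
|\partial_yw_i+a_d\partial_iu|=|2a_d(Ev)_{id}-a_i(Ev)_{dd}|\le C|R| .
$$
Hence, with $q=\int w_i(\cdot,t)\chi'(t)\,dt$,
\begin{equation}\label{eq:q}
|a_d\partial_i\bar u-q|\le C\bar g/\ell .
\end{equation}

Suppose first that $a_i\ne0$. Let $\pi_i(p,t)=p+t(a_d/a_i)e_i$ be the projection along $m_i$, and let $g_i(p)$ be the integral of $g$ over the line $\pi_i^{-1}(p)$. Then $\|g_i\|_1\le CD$ and $|w_i|\le Cg_i\circ\pi_i$ on $(-3,3)^d$. Therefore
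\begin{equation}\label{eq:case1}
\ell|\partial_i\bar u(p)|\le C\bar g(p)+C\fint_{\tilde y}^yg_i(\pi_i(p,t))\,dt .
\end{equation}

Suppose next that $a_i=0$, and let $N\ge1$. If $N\ell>4$, then $\ell|q|\le CN\bar g$. If $N\ell\le4$, we use $|\partial_iq|\le C\bar g/\ell^2$ to compare $q(p)$ with a smooth average of $q(p+se_i)$ over $|s|<N\ell$. In this average we insert \eqref{eq:q}, integrate by parts in $s$, and bound $\bar u$ by \eqref{eq:crude}. In both cases,
\begin{equation}\label{eq:case2}
\ell|\partial_i\bar u(p)|\le\frac CN+CN\bar g(p)+CN\fint_{-N\ell}^{N\ell}\bar g(p+se_i)\,ds .
\end{equation}

Let $Q'$ be a closed coordinate cube of side $\varrho=\max(\ell,|x'-\tilde x'|)\le\ell/\kappa$ containing $x'$ and $\tilde x'$. Let $Q'_i$ be its section through $x'$ in the first $i$ coordinate directions. Averaging in one variable at a time,
$$
\Bigl|\bar u(x')-\fint_{Q'}\bar u\Bigr|\le\varrho\sum_{i<d}\fint_{Q'_i}|\partial_i\bar u| ,
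$$
and the same holds at $\tilde x'$. Let $\mathcal M_i$ be the maximal operator in the first $i$ variables. From \eqref{eq:vertical}, \eqref{eq:case1} and \eqref{eq:case2} we get $u(z)-u(\tilde z)\le C/(\kappa N)+H_1(z)+H_1(\tilde z)$, where
$$
H_1(z)=C_{\kappa,N}\Bigl(\bar g(x')+\sum_{i<d}\mathcal M_i\bar g(x')+\sum_{i<d,\ a_i\ne0}\mathcal M_ig_i(\pi_iz)\Bigr).
$$
Choose $N$ with $C/(\kappa N)\le\vartheta$. Choose $\kappa_0$ with $\kappa_0|a_d/a_i|\le\frac12$ whenever $a_i\neq0$, so that $x'\mapsto\pi_i(x',f(x'))$ is $2$-bi-Lipschitz. The weak $(1,1)$ inequality gives $\int_f\uno_{\{H_1>\vartheta\}}\le C_{\kappa,\vartheta}D$. Set
$$
H=\uno_{B_1}\bigl(2\vartheta+2\bar g+C\uno_{\{H_1>\vartheta\}}\bigr).
$$
Then \eqref{eq:cone} holds, by \eqref{eq:crude} if $H_1>\vartheta$ at one of the two points and by the preceding bound otherwise. Finally $\int_fH\le C\vartheta$ for $D$ small.
\end{proof}

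\begin{proof}[Proof of Proposition~\ref{prop:order}]
By scaling let $L=1$. For $\eps>0$, let $k^\pm$ be smooth probability densities supported in $B(\pm3\eps n,\eps)$. We fix $\kappa\le\kappa_0$ small in terms of $\vartheta$.

{\it Step 1. The flux through an optimal graph.} Let $0\le\rho^\pm\le1$ vanish outside $B_1$, and let $v\in BD(B_{20d})$. Put $p^\pm=\rho^\pm*k^\pm$ and $J^\pm=(\rho^\pm v)*k^\pm$, and define
$$
\Phi(f)=\int_{\{y<f\}}p^++\int_{\{y>f\}}p^-,\qquad j(f)=\int_f(J^--J^+)\cdot(-\nabla f,1).
$$
By compactness $\Phi$ has a minimizer $f$ in $\cL_\kappa$. We claim that every minimizer satisfies
\begin{equation}\label{eq:flux}
j(f)\le(\vartheta\cA+C_\vartheta\cD)(v;0,1),\qquad\text{uniformly in $\eps$.}
\end{equation}

Since $\cL_\kappa$ is convex, $\int_f(p^--p^+)(\tilde f-f)\le0$ for all $\tilde f\in\cL_\kappa$. Taking for $\tilde f$ the vertical and horizontal translates of $f$, we find
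$$
\int_f(p^--p^+)=0,\qquad\int_f(p^--p^+)\nabla f=0 .
$$
Thus $j(f)$ does not change when a constant is added to $v$. It is also continuous with respect to $v\in L^1$. After subtracting a constant and mollifying, we may apply Lemma~\ref{lem:cone} with $A\le\cA$ and with $D$ at most $\cD$ plus an arbitrarily small number.

The variational inequality says that $f$ is a Kantorovich potential. So there is a coupling $\pi$ of the measures $p^-(x',f(x'))\,dx'$ and $p^+(x',f(x'))\,dx'$ with
$$
f(x'_-)-f(x'_+)=\kappa|x'_--x'_+|\qquad\text{for $\pi$-a.e.\ $(x'_-,x'_+)$.}
$$
Let $z_\pm=(x'_\pm,f(x'_\pm))$. Any $z\in z_--{\rm spt}\,k^-$ and $\tilde z\in z_+-{\rm spt}\,k^+$ satisfy the cone condition in \eqref{eq:cone}. Hence the weighted averages
$$
W^-=\frac{(\rho^-(u-H))*k^-}{p^-},\qquad W^+=\frac{(\rho^+(u+H))*k^+}{p^+}
$$
satisfy $W^-(z_-)\le W^+(z_+)$ $\pi$-a.e., and so $\int_fp^-W^-\le\int_fp^+W^+$. Since $\cL_\kappa$ is invariant under translations,
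$$
\int_f(J^-_d-J^+_d)\le\int_fH*(k^-+k^+)\le2\sup_{\tilde f\in\cL_\kappa}\int_{\tilde f}H .
$$
The remaining part of $j(f)$ is at most $C\kappa\cA$ by \eqref{eq:traceineq}. Choosing $C\kappa\le\vartheta/2$ and using the lemma with $\vartheta/4$ gives \eqref{eq:flux}.

{\it Step 2. One time interval.} Write $e(t)=(\vartheta\cA+C_\vartheta\cD)(\bb_t;\xi(t),1)$. Say that a set of pairs is \emph{separated at time $t$} if there is $f\in\cL_\kappa$ such that each of its pairs with $\tau>t$ has $\gamma^+(t)\in\{y\ge f\}$ and $\gamma^-(t)\in\{y\le f\}$. Let $\mathcal S$ be separated at time $s$, and let $s'>s$.

Let $\rho^\pm_t$ be the densities of $\gamma^\pm(t)$ under $\Pi\res(\mathcal S\cap\{\tau>t\})$. Define $\Phi_t$ and $j_t$ from $\rho_t^\pm$ and $v=\bb_t$, and set $G(t)=\min_{\cL_\kappa}\Phi_t$. Because the kernels are shifted, $G(s)=0$. The termination of a pair can only decrease $\Phi_t(f)$. Differentiation along the curves therefore gives
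$$
\Phi_{t'}(f)-\Phi_t(f)\le\int_t^{t'}j_r(f)\,dr\qquad\text{for $t<t'$ and all $f\in\cL_\kappa$.}
$$
For fixed $\eps$, $\sup_f|j_t(f)|$ is integrable, so $G$ is the sum of an absolutely continuous function and a nonincreasing one. Let $t$ be a point of differentiability of $G$ and a Lebesgue point of $t\mapsto\rho_t^\pm\bb_t\in L^1$. Using a minimizer of $\Phi_t$ as a competitor at later times, \eqref{eq:flux} gives $G'(t)\le e(t)$. Hence $G(s')\le\int_s^{s'}e$.

Let $f$ minimize $\Phi_{s'}$. As the densities are bounded, the pairs with a curve on the wrong side of its graph have mass at most $G(s')+C\eps$. Removing them leaves a subset of $\mathcal S$ which is separated at time $s'$.

{\it Step 3. All times.} Enumerate the rational times in $(t_0,t_1)$. By Step 2, starting from $f\equiv y_0$, there is a set $\mathcal S_m$ which is separated at the first $m$ of them and has mass at least $|\Pi|-\int_{t_0}^{t_1}e-1/m$. Let $\chi$ be a weak$^*$ limit point of $\uno_{\mathcal S_m}$ in $L^\infty(\Pi)$. Along the same subsequence $\uno_{\mathcal S_m}\otimes\uno_{\mathcal S_m}\rightharpoonup\chi\otimes\chi$.

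For rational $t$, consider the set of couples of pairs with $t<\tau\wedge\tilde\tau$ that violate \eqref{eq:ordered} at time $t$. It is open and $\chi\Pi\otimes\chi\Pi$-negligible, so it does not meet the square of the support of $\chi\Pi$. By continuity of the curves, this support is ordered. Its $\Pi$-measure is at least $\int\chi\,d\Pi$.
\end{proof}

\section{Blow-up of a merging family}\label{sec:blow}

\subsection{Fields whose deformation has almost constant direction}

Fix a symmetric matrix $M$ with $|M|=1$. Up to sign, there are at most two unit vectors $n$ such that $M=a\odot n$ for some $a$, because the quadratic form of $M$ has at most two linear factors. Call them $n_l$, $1\le l\le p$, where $p\in\{0,1,2\}$, and write $M=a_l\odot n_l$. A \emph{model field} on $B_8$ is a field
\begin{equation}\label{eq:model}
w(x)=\sum_{l=1}^pa_lf_l(x\cdot n_l)+w_0(x),\qquad\text{$f_l$ nondecreasing, $w_0$ Lipschitz,}
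\end{equation}
and its size is $N(w)=\sum_l\|f_l\|_\infty+\|w_0\|_\infty+{\rm Lip}(w_0)$. The next two lemmas are an approximate version of the known rigidity of the equation $Ev=M\mu$, $\mu\ge0$; see \cite{DPR}.

For $K\in L^1(\R^d)$ let $K^l(y)$ be the integral of $K$ over $\{x\cdot n_l=y\}$. Let $\psi_\delta$ be the Gaussian density on $n_l^\perp$ with variance $\delta^{-2}$, and write $K^l\otimes\psi_\delta$ for the function $K^l(x\cdot n_l)\psi_\delta(x')$.

\begin{lemma}\label{lem:synth}
Let $K\in L^1(\R^d)$ with $\int K=0$, and let $\eps>0$. For all small $\delta$ there are $e,\Gamma\in L^1$, with $\|e\|_1\le\eps$, such that
$$
K*\mu=\sum_l(K^l\otimes\psi_\delta)*\mu+e*\mu+\Gamma*R
$$
whenever $v\in BD(\R^d)$ and $Ev=M\mu+R$ with $\mu$ and $R$ finite measures.
\end{lemma}

\begin{proof}
This is a classical spectral synthesis argument. Let $Z$ be the union of $\{0\}$ and the lines $\R n_l$. Let $\mathcal I$ be the set of $F\in L^1$ such that $\hat F$ has compact support disjoint from $Z$. For $\omega\ne0$, let $M_\omega$ be the component of $M$ orthogonal to $\{a\odot\omega:a\in\R^d\}$. It is smooth and nonzero outside $Z$, and $M_\omega:\widehat{Ev}(\omega)=0$. Thus $\hat\mu=-|M_\omega|^{-2}M_\omega:\hat R$ outside $Z$. It follows that for each $F\in\mathcal I$ there is $\Gamma\in L^1$ with $F*\mu=\Gamma*R$.

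For $\chi\in L^1(\R^{d-1})$ with integral one, let $\chi_{l,\delta}$ be the measure on $n_l^\perp$ with density $\delta^{d-1}\chi(\delta\,\cdot)$. Arguing on each hyperplane, for every $F\in L^1$ we have
\begin{equation}\label{eq:spread}
\|F*\chi_{l,\delta}-F^l\otimes\delta^{d-1}\chi(\delta\,\cdot)\|_1\to0\qquad\text{as $\delta\to0$.}
\end{equation}
Similarly, $F*G_{1/\delta}\to0$ in $L^1$ if $\int F=0$ and $G\in L^1(\R^d)$.

Suppose that $\hat F=0$ on $Z$, so that all $F^l$ vanish. Take $\hat\chi=1$ near the origin. By \eqref{eq:spread}, the convolution of $F$ with all the measures $\delta_0-\chi_{l,\delta}$ tends to $F$, and its Fourier transform vanishes near $Z$. (If $p=0$, use $\delta_0-G_{1/\delta}$ with $\hat G=1$ near the origin.) After a cutoff at high frequencies we see that $F\in\overline{\mathcal I}$.

Now let $\chi$ be Gaussian, and let $F$ be the convolution of $K$ with all the $\delta_0-\chi_{l,\delta}$. Then $\hat F=0$ on $Z$. Moreover $K-\sum_lK^l\otimes\psi_\delta-F\to0$ in $L^1$ by \eqref{eq:spread}. Indeed, if $p=2$ the additional term $K*\chi_{1,\delta}*\chi_{2,\delta}$ has the form $K*G_{1/\delta}$ with $G$ a nondegenerate Gaussian. The lemma follows.
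\end{proof}

The linear map $\mathcal T(\omega)A=2|\omega|^{-2}A\omega-|\omega|^{-4}(A\omega\cdot\omega)\omega$ satisfies $\mathcal T(\omega)(a\odot\omega)=a$. Hence
\begin{equation}\label{eq:K}
v-P_1v=\mathcal K*Ev,\qquad\hat{\mathcal K}=-i(1-\hat\varphi)\mathcal T .
\end{equation}
The kernel $\mathcal K$ is odd. It is integrable, being $O(|x|^{1-d})$ at the origin and $O(|x|^{-1-d})$ at infinity.

\begin{lemma}\label{lem:model}
For every integer $k\ge1$ there are nonnegative $K,\Gamma\in L^1(\R^d)$, with $\|K\|_1\le C$ and $C$ independent of $k$, such that the following holds. Let $v\in BD(\R^d)$, $\mu=|Ev|$, $R=Ev-M\mu$, $r>0$, and put $\Lambda_r=K_r*\mu+\Gamma_r*|R|$.
\begin{itemize}
\item[(a)] $|DP_{2^{-k}r}v-DP_rv|\le\Lambda_r$ almost everywhere.
\item[(b)] For $x_0\in\R^d$ let $\tilde v(z)=r^{-1}\bigl(v(x_0+rz)-P_rv(x_0)\bigr)$. There is a model field $w$, depending in a Borel way on $(v,x_0)$, such that
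$$
c_r(x_0):=N(w)+\|\tilde v\|_{BD(B_8)}+k\|\tilde v-w\|_{L^1(B_8)}+k\bigl|E\tilde v-M|E\tilde v|\bigr|(B_8)
$$
satisfies $c_r(x_0)\le C|DP_rv(x)|+\Lambda_r(x)$ whenever $|x-x_0|\le2r$.
\end{itemize}
\end{lemma}

\begin{proof}
We may take $r=1$ and $x_0=0$. Let $\varphi^0$ be the one-dimensional Gaussian.

(a) The difference equals $\mathcal K'*Ev$, where $\mathcal K'$ is an integrable kernel with zero mean and symbol $(\hat\varphi(2^{-k}\omega)-\hat\varphi(\omega))\mathcal T(\omega)\otimes\omega$. Restricting the symbol to $\R n_l$ shows that
$$
(\mathcal K'M)^l=(\varphi^0_{2^{-k}}-\varphi^0)\,a_l\otimes n_l ,
$$
whose $L^1$ norm is at most $2|a_l|$. Apply Lemma~\ref{lem:synth} to $\mathcal K'M$ with $\eps=1$.

(b) In the same way $(\mathcal KM)^l=a_l\varkappa$, where $\varkappa\in L^1(\R)$ and $\varkappa'=\delta_0-\varphi^0$. By \eqref{eq:K} and Lemma~\ref{lem:synth}, for some $\delta\le1/k$,
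$$
v=P_1v+\sum_la_l(\varkappa\otimes\psi_\delta)*\mu+e*\mu+\Gamma'*R,\qquad\|e\|_1\le1/k .
$$
For a function $g$ write $g^*(x)=\sup_{B(x,10)}|g|$, and let $|x|\le2$. Let $m_l$ be the image of $\psi_\delta(z')\mu(dz)$ under $z\mapsto z\cdot n_l$. For $z\in B_8$,
$$
\bigl|(\varkappa\otimes\psi_\delta)*\mu(z)-\varkappa*m_l(z\cdot n_l)\bigr|\le8\,(\varkappa^*\otimes|\nabla\psi_\delta|^*)*\mu(x),
$$
and the kernel on the right has norm at most $C\delta$. Define
$$
w(z)=P_1v(z)-P_1v(0)+\sum_la_l\,\varkappa*m_l(z\cdot n_l).
$$
Then $\|\tilde v-w\|_{L^1(B_8)}\le K'*\mu(x)+\uno_{B_{10}}*|\Gamma'|*|R|(x)$, with $\|K'\|_1\le C/k$.

The function $f_l(y)=m_l((-8,y])$ is nondecreasing, and $\varkappa*m_l-f_l$ has derivative $-\varphi^0*m_l$ on $(-8,8)$. The contribution of these two functions to $N(w)$ is at most
$$
C\bigl((\varkappa^*+(\varphi^0)^*+\uno_{[-10,10]})\otimes\psi_\delta^*\bigr)*\mu(x).
$$
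Second derivatives of $v$ are combinations of first derivatives of $Ev$. So the Lipschitz constant of $P_1v$ on $B_8$ is at most $|DP_1v(x)|+C|\nabla\varphi|^**\mu(x)$. These kernels have norms bounded independently of $k$. The remaining terms of $c_1(0)$ are bounded by those already estimated and by $\uno_{B_{10}}*(\mu+k|R|)(x)$.
\end{proof}

\subsection{Choice of the scale}

Let $\Xi$ be a Borel map from $\R^{1+d}$ to the symmetric matrices of norm one such that $E\bb=\Xi|E\bb|$. A \emph{rescaling} is a change of variables $s=s(t)$, $z=(x-\xi(t))/r$, with $s$ and $\xi$ locally absolutely continuous and $\dot s\ge1$. It maps characteristics of $\bb$ to characteristics of
$$
\frac{\bb(t,\xi(t)+rz)-\dot\xi(t)}{r\dot s(t)} .
$$
It preserves regularity of a measure on pairs, if masses are multiplied by $r^{-d}$, and it preserves \eqref{eq:ordered}. From now on we write $h=\gamma_1-\gamma_2$.

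\begin{proposition}\label{prop:blow}
Let $\Pi\neq0$ be regular and merging. There are a matrix $M$ in the $\lambda$-essential range of $\Xi$ and constants $c,T_*>0$ such that, for every $k$, a suitable rescaling transforms $\bb$ and a restriction of $\Pi$ into $\bb^k$ and $\Pi^k$ with these properties.
\begin{itemize}
\item[(i)] For a.e.\ $s\in(0,T_*)$ there is a model field $w^k_s$, measurable in $s$, with $N(w^k_s)\le1$ and
$$
\|\bb^k_s-w^k_s\|_{L^1(B_8)}+\bigl|E\bb^k_s-M|E\bb^k_s|\bigr|(B_8)\le1/k .
$$
\item[(ii)] $|\Pi^k|\ge c$. Each pair is defined at $s=0$, with $|h(0)|\ge c$, and $|h|\le1$ for $s\ge0$. Moreover it reaches $|h|\le2^{-k}$ at some time in $[0,T_*-1]$, and $|\gamma_1|\le2$ from $s=0$ to that time.
\end{itemize}
\end{proposition}

\begin{proof}
All constants in this proof are independent of $k$.

{\it Step 1. Localization.} After restricting $\Pi$ we may assume that all graphs lie in a compact set. The scales chosen below can be taken arbitrarily small, so we may cut off $\bb$ far from this set and assume $\bb\in L^1(\R;BD(\R^d))$. This does not affect the pairs, and we keep the cut-off field in Section~\ref{sec:merge}. Let $\mu=|E\bb|$.

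There is a Borel set $S_0$ with $\lambda(S_0)>0$ and $\mu\res S_0\le C\lambda$. Take $M$ in the essential range of $\Xi$ for $\lambda\res S_0$, and put $R=E\bb-M\mu$. For each $m$ choose a compact set $S_m\subseteq S_0\cap\{|\Xi-M|<1/m\}$ with $\lambda(S_m)>0$. Then choose an open set $U_m\supseteq S_m$ with
$$
\mu(U_m)\le C\lambda(S_m),\qquad|R|(U_m)\le C\lambda(S_m)/m .
$$
Restrict $\Pi$ to the pairs ending in $S_m$. Shorten them to final arcs of duration at most $1$ whose graphs lie in a fixed compact subset of $U_m$. Call the result $\Pi_m$, and let $\EE_m$ be the expectation for $\Pi_m/|\Pi_m|$. By regularity, for $0\le K\in L^1$ and $j=1,2$,
\begin{equation}\label{eq:load}
\limsup_{r\to0}\EE_m\int K_r*(\mu_t+m|R_t|)(\gamma_j(t))\,dt\le C\|K\|_1 .
\end{equation}

{\it Step 2. A scale with small deformation and bounded rotation.} By \eqref{eq:K} there is $0\le G\in L^1$ such that, for all $r$ and almost everywhere,
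\begin{equation}\label{eq:G}
r^{-1}|\bb-P_r\bb|+\sup_{B(\cdot,2r)}|EP_r\bb|\le G_r*\mu .
\end{equation}
Let $r_i=2^{-i}$. For each pair let $t_i$ be the last time at which $|h|\ge r_i$, or the initial time if there is none. These times are nondecreasing, and $|h(t_i)|=r_i$ for $i$ large. Along a subsequence $N\to\infty$, depending on $m$, the limits
$$
F_m(l)=\lim_N\frac1N\sum_{i<N}\EE_m\int_{t_{i+l}}^{t_{i+l+1}}G_{r_i}*\mu_t(\gamma_1)\,dt
$$
exist for all $l\ge0$, and $\sum_lF_m(l)\le C$ by \eqref{eq:load}. Along a subsequence in $m$ we have $F_m(l)\to F(l)$ for all $l$, with $\sum_lF(l)\le C$. Fix $l_0\ge1$ with $\sum_{l\ge l_0}F(l)<10^{-3}$.

Given $k$, take $K$, $\Gamma$ and $\Lambda_r$ from Lemma~\ref{lem:model}, applied to $\bb_t$. Fix $m\ge\|\Gamma\|_1$ with $\sum_{l_0\le l<l_0+k}F_m(l)<10^{-3}$. Set $I_i=[t_{i+l_0},t_{i+l_0+k}]$ and
$$
Y_i=\int_{I_i}G_{r_i}*\mu_t(\gamma_1)\,dt,\qquad X_i=\int_{I_i}\bigl(C|DP_{r_i}\bb|+\Lambda_{r_i}\bigr)(t,\gamma_1)\,dt ,
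$$
with $C$ as in Lemma~\ref{lem:model}(b). By \eqref{eq:load}, $\limsup_j\EE_m\int\Lambda_{r_j}(t,\gamma_1)\,dt\le C$. By Lemma~\ref{lem:model}(a),
$$
|DP_{r_i}\bb|\le\sum_{0\le j\le i,\ j\equiv i\ ({\rm mod}\ k)}\Delta_j,
$$
where $\Delta_j=\Lambda_{r_{j-k}}$ for $j\ge k$ and $\Delta_j=|DP_{r_j}\bb|$ for $j<k$. For fixed $j$, the intervals $I_i$ with $i\equiv j$ do not overlap. Hence
$$
\limsup_{N\to\infty}\frac1N\sum_{i<N}\EE_mX_i\le C .
$$
So there are arbitrarily large $i$ with $\EE_mY_i\le10^{-2}$ and $\EE_mX_i\le C$. We take such an $i$ and write $r=r_i$.

{\it Step 3. A ball containing many pairs.} By \eqref{eq:load} and \eqref{eq:G} there is $\beta\in(0,1)$, independent of $k$, such that for $i$ large the following hold on a set $\mathcal S$ of $\Pi_m$-measure at least $|\Pi_m|/2$:
$$
Y_i\le\tfrac14,\quad X_i\le C_1,\quad|h(t_{i+l_0})|=2^{-l_0}r,\quad\sum_{j=1}^2\int|\bb-P_{\beta r}\bb|(t,\gamma_j)\,dt\le2^{-l_0-2}r .
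$$
For a pair in $\mathcal S$, let $J\subseteq I_i$ be the interval from $t_{i+l_0}$ to the first later time at which $|h|=2^{-l_0-1}r$. Let $\tilde G=\sup_{B(\cdot,1)}\varphi_\beta$. On $J$,
$$
\Bigl|\frac{d|h|}{dt}\Bigr|\le\sum_j|\bb-P_{\beta r}\bb|(t,\gamma_j)+r\,\tilde G_r*\mu_t(\gamma_1),
$$
and therefore $\int_J\tilde G_r*\mu_t(\gamma_1)\,dt\ge2^{-l_0-2}$.

Let $\hat\rho_t$ be the density of $\gamma_1(t)$ under $\Pi_m\res(\mathcal S\cap\{t\in J\})$, and let $\Theta=\sup_{t,x}r^{-d}\int_{B(x,r)}\hat\rho_t$. Since $\tilde G$ is even, bounded and rapidly decreasing,
$$
2^{-l_0-3}|\Pi_m|\le\int\tilde G_r*\hat\rho\,d\mu\le C\Theta\,\mu(U_m)+o(1)\le C\Theta|\Pi_m|+o(1)
$$
as $i\to\infty$. So for $i$ large there are $\bar t$ and $\bar x$ such that
$$
\mathcal S'=\mathcal S\cap\{\bar t\in J,\ |\gamma_1(\bar t)-\bar x|<r\}
$$
has mass at least $cr^d$.

{\it Step 4. The rescaling.} Let $\dot\xi=P_r\bb(t,\xi)$ with $\xi(\bar t)=\bar x$, and set
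$$
s(t)=\int_{\bar t}^t\bigl(1+c_r(t',\xi(t'))\bigr)\,dt',\qquad T_*=C_1+2 .
$$
The integrand is locally integrable, since averaging the bound of Lemma~\ref{lem:model}(b) in $x$ gives $c_r\le C_{k,r}\|\bb_t\|_{BD}$. Property (i) holds by the definition of $c_r$.

Consider a pair in $\mathcal S'$. As long as $|\gamma_1-\xi|\le2r$, \eqref{eq:G} gives $\frac d{dt}|\gamma_1-\xi|\le2r\,G_r*\mu_t(\gamma_1)$. Since $Y_i\le\frac14$, we have $|\gamma_1-\xi|\le2r$ from $\bar t$ to the end of $I_i$. Lemma~\ref{lem:model}(b) then gives $s\le1+X_i\le T_*-1$ at the end of $I_i$. This proves (ii).
\end{proof}

\section{Proof of Theorem~\ref{thm:merge}}\label{sec:merge}

Let $\Pi\ne0$, and take $M$, $\bb^k$ and $\Pi^k$ from Proposition~\ref{prop:blow}. In Steps 1--5 we show that
\begin{equation}\label{eq:goal}
\text{${\rm tr}\,M<0$, and a set of positive $\Pi$-measure is ordered from some time $t_0<\tau$ on,}
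\end{equation}
for a suitable direction $n$ and a suitable labelling of $\gamma_1,\gamma_2$ as $\gamma^+,\gamma^-$.

\smallskip
{\it Step 1. The limit.} Restrict each pair of $\Pi^k$ to $[0,\hat\tau]$, where $\hat\tau$ is the least of its final time, of $T_*$, and of the exit time of $\gamma_1$ from $B_4$. Along a subsequence, the components of $w^k$ converge weakly$^*$ in $L^\infty$ to those of a time-dependent model field $w$, with monotone $f_l(s,\cdot)$ and with $N(w_s)$ bounded.

By (i) and regularity, the curves solve $\dot\gamma=w^k(s,\gamma)$ up to an error whose integral in $s$ and $\Pi^k$ is $O(1/k)$. As the $w^k$ are uniformly bounded, a subsequence of $\Pi^k$ converges narrowly to a measure $\Pi^\infty\ne0$. This measure is regular by lower semicontinuity.

Its curves are characteristics of $w$. Indeed, the $w^k_s$ are bounded in $BV$, so mollifying them in space at scale $\eps$ adds $O(\eps)$ to the error above. The mollified fields are uniformly Lipschitz in space and converge weakly$^*$, so their integrals along uniformly convergent curves converge. We then let $\eps\to0$, using the regularity of $\Pi^\infty$.

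By (ii), $\Pi^\infty$-a.e.\ pair has a first meeting time $\tau'\in(0,\hat\tau]$, with $\tau'\le T_*-1$ and $|\gamma_1(\tau')|\le2$. In particular $w$ is not Lipschitz, so $p\ge1$. If $p=1$ we set $f_2=0$.

\smallskip
{\it Step 2. Only one direction matters.} Let $\alpha_l\ge0$ be the space-time measure $\partial_{n_l}[f_l(s,x\cdot n_l)]$. The singular part $\alpha^s_1$ is concentrated on the set $Z$ where $f_1(s,\cdot)$ has infinite upper derivative at $x\cdot n_1$. Each time slice of $Z$ is the preimage of a null set under $x\mapsto x\cdot n_1$, so $\alpha_2(Z)=0$ by Fubini's theorem. The law of $(\tau',\gamma_1(\tau'))$ charges $Z$ or its complement. After possibly exchanging the indices, it therefore charges a compact set $S$ with $\alpha_2^s(S)=0$. (If $p=1$, any compact set of positive measure will do.)

We restrict $\Pi^\infty$ to the pairs whose first meeting point is in $S$, and write $(a,n,f)=(a_1,n_1,f_1)$. Put
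$$
V_l(s,x,\varrho)=f_l(s,x\cdot n_l+\varrho)-f_l(s,x\cdot n_l-\varrho),\qquad I_\delta=[\tau'-\delta,\tau'+\delta]\cap[0,\hat\tau].
$$
Regularity gives $\iint_0^{\hat\tau}V_1(s,\gamma_1,\varrho)\,ds\,d\Pi^\infty\le C\varrho$ for $\varrho\le1$. Moreover
\begin{equation}\label{eq:V2}
\lim_{\delta\to0}\limsup_{\varrho\to0}\frac1\varrho\iint_{I_\delta}V_2(s,\gamma_1,\varrho)\,ds\,d\Pi^\infty=0 .
\end{equation}
To see this, note that $V_2/(2\varrho)$ is an average of translates of $\alpha_2$. The occupation density of the arcs $\gamma_1|_{I_\delta}$ is at most $1$, has integral $O(\delta)$, and vanishes outside the $C\delta$-neighbourhood of $S$. The first two facts handle the absolutely continuous part of $\alpha_2$, and the first and third handle its singular part.

Let $\Lambda\ge1$ be a constant depending only on $a$ and $n$, to be fixed in Step 4. Let $\eps>0$ be small. From now on $c$ and $C$ do not depend on $\eps$. Choose first $\delta$ and then $r$ small. By Chebyshev's inequality, on a set $\mathcal S$ of mass at least $c$ we have $|h|>r$ somewhere in $(\tau'-\delta,\tau')$, and
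\begin{gather}
\int_0^{\hat\tau}V_1(s,\gamma_1,\varrho)\,ds\le C\varrho\qquad\text{for $\varrho=\eps r$ and $\varrho=\Lambda r$,}\label{eq:S1}\\
\int_{I_\delta}\bigl(V_2(s,\gamma_1,\Lambda r)+\Lambda r\bigr)\,ds\le\eps^2r .\label{eq:S2}
\end{gather}
Fix a pair in $\mathcal S$. If two characteristics $\gamma,\tilde\gamma$ of $w$ stay within $\Lambda r$ of its curve $\gamma_1$ on a subinterval of $I_\delta$, then by \eqref{eq:S2}
\begin{equation}\label{eq:diff}
\frac d{ds}(\gamma-\tilde\gamma)=a\bigl(f(s,\gamma\cdot n)-f(s,\tilde\gamma\cdot n)\bigr)+{\rm err},\qquad\int|{\rm err}|\,ds\le\eps r .
\end{equation}

\smallskip
{\it Step 3. The sign.} For a pair in $\mathcal S$, let $s_r$ be the last time before $\tau'$ at which $|h|=r$. Suppose that $a\cdot n\ge0$. By \eqref{eq:diff}, $|h\cdot n|$ can decrease by at most $\eps r$ on $[s_r,\tau']$. As $h(\tau')=0$, we get $|h\cdot n|\le\eps r$ on this interval. Then \eqref{eq:diff} and \eqref{eq:S1} give
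$$
r\le|a|\int V_1(s,\gamma_1,\eps r)\,ds+\eps r\le C\eps r,
$$
which is false for small $\eps$. Hence ${\rm tr}\,M=a\cdot n<0$.

Let $\pi_a$ be the projection onto $n^\perp$ along $a$. In the situation of \eqref{eq:diff},
\begin{equation}\label{eq:mono}
\begin{gathered}
\text{$((\gamma-\tilde\gamma)\cdot n)^+$ increases by at most $\eps r$,}\\
\text{and $\pi_a(\gamma-\tilde\gamma)$ changes by at most $C\eps r$.}
\end{gathered}
\end{equation}

\smallskip
{\it Step 4. A tube in which many pairs end.} Let $J$ be the interval from $s_r$ to the first later time at which $|h|=r/2$. On $J$ we have $|\pi_ah|\le C\eps r$, hence $|h\cdot n|\ge c_0r$ with $c_0=c_0(a,n)\in(0,1)$. By \eqref{eq:diff}, $\int_JV_1(s,\gamma_1,r)\,ds\ge cr$. Define $\hat\rho$ and $\Theta$ from $\Pi^\infty\res\mathcal S$ and $J$ as in Step 3 of Proposition~\ref{prop:blow}. Since $V_1(s,x,r)\le V_1(s,\tilde x,2r)$ for $|x-\tilde x|\le r$,
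$$
cr\le\iint\hat\rho\,V_1(s,x,r)\,dx\,ds\le C\Theta\iint_{B_5}V_1(s,x,2r)\,dx\,ds\le C\Theta r .
$$
Thus $\Theta\ge c$. We cover the ball so obtained by balls of radius $c_0r/4$, and we fix the sign of $h\cdot n$. This yields a time $s_0$, a number $y_0$ and a set $\mathcal S'\subseteq\mathcal S$ of mass at least $cr^d$ with the following properties. For its pairs $\tau'-\delta<s_0<\tau'$, the points $\gamma_1(s_0)$ lie in one of the small balls, and, with a fixed labelling of the two curves,
\begin{equation}\label{eq:sep}
\gamma^+(s_0)\cdot n>y_0>\gamma^-(s_0)\cdot n .
\end{equation}

Take two pairs in $\mathcal S'$, with first curves $\gamma_1$ and $\bar\gamma_1$. At time $s_0$ all four curves are within $2r$ of $\bar\gamma_1$. By \eqref{eq:mono} and a continuity argument, they remain within $R_0r$ of $\bar\gamma_1$ until time $s_0+\delta$, as long as both pairs are defined. Here $R_0$ depends only on $a$ and $n$, and we fix $\Lambda=100dR_0$.

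Suppose that both pairs have $\hat\tau>s_0+\delta$. Each has met before time $s_0+\delta$. So at that time, by \eqref{eq:mono} and \eqref{eq:sep},
$$
|(\gamma^+-\gamma^-)\cdot n|,\quad|(\bar\gamma^+-\bar\gamma^-)\cdot n|,\quad(\gamma^--\bar\gamma^+)\cdot n,\quad(\bar\gamma^--\gamma^+)\cdot n
$$
are all at most $\eps r$. Thus all such pairs are then located in a set of volume $C\eps r^d$. By regularity their mass is at most $C\eps r^d$, and we discard them.

Among the remaining pairs choose one, with first curve $\xi$ and final time $\bar\tau$, such that those with $\hat\tau\le\bar\tau$ have mass at least $cr^d$. Extend $\xi$ as a constant up to $s_1=\bar\tau+\eps^2r$, and set $L=2R_0r$. Let $\mathcal O$ be the set of pairs satisfying \eqref{eq:sep} and
$$
s_0<\hat\tau<s_1,\qquad|\gamma^\pm-\xi|<L\quad\text{on $[s_0,\hat\tau]$.}
$$
This set is open, and its mass in the limit is at least $cr^d$. So $\Pi^k(\mathcal O)\ge cr^d/2$ for large $k$. For $\delta$ and $r$ small we have $s_1<T_*$ and $|\xi|+L<4$ on $[s_0,s_1]$. Hence $\hat\tau$ is the true final time of the pairs of $\Pi^k$ in $\mathcal O$.

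\smallskip
{\it Step 5. Back to $\bb^k$.} Define $V^k_l$ from $w^k$. Bounding $V_l^k(s,\xi,\Lambda r/2)$ by the average of $V_l^k(s,\xi,\varrho)$ over $\varrho\in(\Lambda r/2,\Lambda r)$, and using weak$^*$ convergence, we get
$$
\limsup_{k\to\infty}\int_{s_0}^{s_1}V^k_l(s,\xi,\Lambda r/2)\,ds\le\int_{s_0}^{s_1}V_l(s,\xi,\Lambda r)\,ds .
$$
By \eqref{eq:S1} and \eqref{eq:S2}, the right side is at most $Cr$ for $l=1$ and at most $C\eps^2r$ for $l=2$. Also $s_1-s_0\le C\eps^2$. By (i), the measures $|E\bb^k|$ converge weakly to $M:Ew$, and
$$
|Ew_s|(B(\xi,\Lambda r))\le Cr^{d-1}\bigl(V_1(s,\xi,\Lambda r)+V_2(s,\xi,\Lambda r)+r\bigr).
$$
Since $20dL\le\Lambda r/2$, these bounds and (i) give
$$
\limsup_{k\to\infty}\int_{s_0}^{s_1}\cA(\bb^k_s;\xi,L)\,ds\le Cr^d,\qquad\limsup_{k\to\infty}\int_{s_0}^{s_1}\cD(\bb^k_s;\xi,L)\,ds\le C\eps^2r^d .
$$
Choose $\vartheta$ with $C\vartheta<c/8$, then $\eps$ with $C_\vartheta C\eps^2<c/8$, and then $k$ large. Proposition~\ref{prop:order}, applied to $\bb^k$ and $\Pi^k\res\mathcal O$, gives an ordered set of positive measure. Undoing the rescaling proves \eqref{eq:goal}.

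\smallskip
{\it Step 6. Conclusion.} Suppose that $\lambda(N)>0=(D\cdot\BB)^-(N)$ for a Borel set $N$. We can choose $\Xi$ with ${\rm tr}\,\Xi\ge0$ on $N$. Applying \eqref{eq:goal} to the pairs that end in $N$ gives a contradiction. Hence $\lambda\ll(D\cdot\BB)^-$.

Let two pairs of an ordered set end at $(\tau,z)$ and $(\tilde\tau,\tilde z)$, with $\tau\le\tilde\tau$. Apply \eqref{eq:ordered} at time $\tau$, in both orders. This gives
$$
|(z-\tilde z)\cdot n|\le|(z-\tilde z)'|+2\max_\pm|\tilde\gamma^\pm(\tau)-\tilde z| .
$$
The last term vanishes if $\tau=\tilde\tau$, and it is at most $C|\tau-\tilde\tau|$ if $\bb$ is locally bounded. So each time slice of the set of endpoints lies in a Lipschitz graph, and in the bounded case the whole set lies in a front.

Since \eqref{eq:goal} applies to every nonzero restriction of $\Pi$, an exhaustion argument shows that $\lambda$ is concentrated on countably many compact sets of this kind. On their union $D\cdot\BB$ coincides with $D^j\cdot\BB$. \qed

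\section{The Eulerian results}

\begin{corollary}\label{cor:disjoint}
Let $w_1,w_2\in L^\infty_{\rm loc}(\Omega)$ be nonnegative with $w_1w_2=0$, and let $\sigma_i=D\cdot(w_i\BB)$ be Radon measures. Then
$$
\sigma_1^-\wedge\sigma_2^-\ll(D^j\cdot\BB)^-,\qquad\sigma_1^+\wedge\sigma_2^+\ll(D^j\cdot\BB)^+ .
$$
If $\bb\in L^\infty_{\rm loc}(\R^{1+d})$, both measures on the left are concentrated on countably many fronts.
\end{corollary}

\begin{proof}
The statement is local, so we may assume that the $w_i$ have compact support and are at most $1$. Let $\eta_i$ be given by Theorem~\ref{thm:rep}, and let $\eta_{i,z}$ be its conditional law given the final point $z$. Set $\lambda=\sigma_1^-\wedge\sigma_2^-$ and
$$
\Pi=\int\eta_{1,z}\otimes\eta_{2,z}\,d\lambda(z),
$$
restricting the two curves to their common interval. The marginals are dominated by the $\eta_i$, so $\Pi$ is regular. Almost every pair has $w_i(t,\gamma_i(t))>0$ for $i=1,2$ and a.e.\ $t$, so its two curves differ at a.e.\ time. Hence $\Pi$ is merging, and Theorem~\ref{thm:merge} applies. For the positive parts, reverse time.
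\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:defect}]
By Lemma~\ref{lem:comm}, $\sigma$ is a Radon measure. If $w_1$ and $w_2$ are the positive and negative parts of $\rho$, then $D\cdot(w_i\BB)=\sigma/2$. So Corollary~\ref{cor:disjoint} gives (a), and in the bounded case it shows that $\sigma$ is concentrated on countably many fronts.

On a front, let $\rho^\pm$ now denote the one-sided values from Lemma~\ref{lem:trace}. By \eqref{eq:jump}, $\rho^+\theta^++\rho^-\theta^-=0$ and $\sigma$ has density $|\rho^+|\theta^++|\rho^-|\theta^-$. This density vanishes where $\theta^+\theta^-\le0$. It equals $2|\Tr(\rho\BB)|$ on $\Sigma_e$ and $-2|\Tr(\rho\BB)|$ on $\Sigma_c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniq}]
Extend a solution $\rho\in\cR$ on $(0,T')$ by $\rho_t=\rho_0$ for $t<0$. It then solves \eqref{eq:CE} in $\{t<T'\}$. If $D\cdot(|\rho|\BB)\le0$, then testing with spatial cutoffs and using \eqref{eq:growth} gives $\|\rho_t\|_1\le\|\rho_0\|_1$ for a.e.\ $t$, and by weak continuity for all $t$.

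Together with Theorem~\ref{thm:defect} and linearity, this proves (a), the implication (i)$\Rightarrow$(ii), and the first assertion of (c). If $\rho\ge0$, the two traces of $\rho\BB$ on $\Sigma_e$ are nonnegative by Lemma~\ref{lem:trace}. They have zero sum, so they vanish. This completes (c).

Suppose now that $\Haus d(\Sigma_e)>0$. Choose a front $\Gamma$ and a compact set $K\subseteq\Gamma\cap\{0<t<T\}$, with $\Haus d(K)>0$, on which $\theta^\pm>0$. Let $\chi\ge0$ be a test function equal to $1$ near $K$. Apply Theorem~\ref{thm:rep} to $\chi\uno_{U^\pm}$, obtaining measures $\eta^\pm$. By \eqref{eq:jump}, the laws of their initial points equal $\theta^\pm\Haus d$ on $K$.

For rational $T'<T$, let $\lambda^\pm_{T'}$ be the law of the initial points of those curves which start in $K$ and have $t^-<T'<t^+$. For $\Haus d$-a.e.\ $(t,x)\in K$, both densities are positive at $(t,x)$ when $T'>t$ is close enough to $t$. Hence $\lambda=\lambda^+_{T'}\wedge\lambda^-_{T'}\ne0$ for some $T'$.

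Multiply these two families of curves by weights in $[0,1]$, depending on the initial point, so that both have initial law $\lambda$. Let $\rho$ be the difference of their occupation densities. It is bounded, compactly supported, zero for small $t$, and it solves \eqref{eq:CE} for $t<T'$. It is not identically zero for $t<T'$, because the two densities live on opposite sides of $\Gamma$. So (ii) fails.

Finally, under the lower bound on the divergence, mollification of $\bb$ gives a solution of class $\cR$ up to time $T$ from any initial time and any datum in $L^1\cap L^\infty$; see \cite[Section~5]{ABRV}. In particular the solution just constructed extends to $(0,T)$. This proves the last assertion of (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chain}]
We first use $m'=m+|E\bb|$ in place of $m$. Apply Lemma~\ref{lem:comm} to a countable rational subspace which is dense in $C^1$. We obtain compactly supported distributions $L_z$ on $\R^N$, of order at most one, with $D\cdot(h(w)\BB)=L_z(h)m'$ for all $h\in C^1$.

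Apply Corollary~\ref{cor:disjoint} to $h_1(w)$ and $h_2(w)$, for a countable dense family of couples of nonnegative test functions with disjoint supports. We find a countable union $\Sigma$ of fronts such that, for $m'$-a.e.\ $z\notin\Sigma$,
$$
L_z(h_1)L_z(h_2)\le0\qquad\text{whenever $h_1,h_2\ge0$ have disjoint supports.}
$$
If the support of $L_z$ has at most one point, then $L_z$ has the first form. Otherwise, take disjoint neighbourhoods of two points of the support. The inequality shows that $L_z$ is nonnegative on one of them and nonpositive on the other. This excludes a third point, and $L_z$ is a sum of two Dirac masses of opposite signs.

On $\Sigma$ we have $m'\ll\Haus d$. There \eqref{eq:jump} and Lemma~\ref{lem:trace} give the second form, with $(c_1,c_2)$ proportional to $(\theta^+,\theta^-)$.

A functional of either form which vanishes on affine functions is zero. So $L_z=0$ for $m'$-a.e.\ $z$ at which $dm/dm'=0$, and we may replace $m'$ by $m$.
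\end{proof}

\end{document}
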